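\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
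\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\mathbf e}
\newcommand{\va}{\mathbf a}
\newcommand{\vf}{\mathbf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hw}{top}

\begin{document}
\title[Ratner's theorem with a uniform rate]{Ratner's equidistribution theorem with a polynomial rate, uniformly in the discrete subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of Ratner's equidistribution theorem with a polynomial error term for quotients of semisimple groups by arbitrary lattices. No arithmetic property of the lattice is used, and the constants depend on it only through its covolume and its spectral gap. The underlying statement holds for all discrete subgroups. For an absolutely simple group of higher rank we obtain a single estimate for all lattices, with an explicit algebraic obstruction.
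\end{abstract}
\maketitle

\section{Introduction}

\subsection{Ratner's theorem and the role of the lattice}
The following theorem is due to Ratner \cite{R2}.

\begin{thm}
Let $\Gamma$ be a lattice in a connected Lie group $G$ and let $\{u(r)\}$ be a one-parameter unipotent subgroup. Every orbit $\{u(r)x\}$ in $G/\Gamma$ is equidistributed in a closed orbit of finite volume of a subgroup of $G$.
\end{thm}

Nothing is assumed here about $\Gamma$, and the measure classification behind the theorem \cite{R1,MT} holds for every discrete subgroup. The known quantitative versions are much more restrictive.

Polynomial rates are known for nilmanifolds \cite{GT}, for horospherical subgroups \cite{KM1}, for some torus bundles \cite{St}, and for closed orbits of semisimple groups \cite{EMV}. For non-horospherical flows on semisimple quotients, the first results were those of Lindenstrauss, Mohammadi and Wang \cite{LMW} for $\SL(2,\mathbb C)$ and $\SL(2,\R)^2$, and of Yang \cite{Ya} for a root subgroup acting on $\SL(3,\R)/\SL(3,\Z)$. These were followed by regular unipotent flows in rank two \cite{LMWY}, products of $\SL_2$ factors \cite{LMY}, and further families treated by Lin \cite{Li}. In all these works the lattice is fixed and is arithmetic, or at least has algebraic entries. Heights of lattice elements supply the initial dimension of the orbit, and a projection theorem or a Kakeya-type estimate suited to the group then improves it.

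In this paper we give an argument in which the discrete subgroup plays no part. It applies to all semisimple groups, and its constants are the same for all discrete subgroups. Arithmetic is used only afterwards, to identify the obstruction.

\subsection{Notation}
\begin{enumerate}
\item $G$ is the identity component of a semisimple real linear algebraic group, $\Gamma<G$ is discrete, and $X=G/\Gamma$.
\item $H<G$ is the image of a homomorphism from $\SL(2,\R)$, and it projects nontrivially to every simple factor. We write $a(t)$ and $u(r)$ for the images of
\[
\begin{bmatrix}2^{t/2}&\\&2^{-t/2}\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}1&r\\&1\end{bmatrix}.
\]
Logarithms are in base $2$.
\item We fix a Euclidean norm on $\fg$. It defines a right invariant metric and a Haar measure on $G$, a metric and a volume on $X$, and a distance between subspaces of $\fg$. When $\Gamma$ is a lattice, $\mu$ is the invariant probability measure.
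\item $X_\varpi$ is the set of points of injectivity radius at least $\varpi$, and $\|f\|_S$ is the $C^{\dim G}$ norm of $f$.
\item Implied constants, and positive constants denoted by $C$ or $\alpha$, depend only on $G$ and $H$ unless we say otherwise. They may change from line to line.
\end{enumerate}
Every unipotent one-parameter subgroup lies in a copy of $\SL(2,\R)$, and $a(t)u(r)x=u(2^tr)a(t)x$. So the results below describe arbitrary unipotent orbits of length $2^t$ which project nontrivially to each factor.

\subsection{Main results}
We first describe the obstruction.

\begin{defn}\label{def:sing}
Let $0<\theta<1$ and let $\ell\ge1$ be an integer. A point $z\in X$ is \emph{$(\theta,\ell)$-singular} if there is a Lie algebra $\fh\subset\fm\subsetneq\fg$ with the following property. The set of $\sigma\in[-2^\ell,2^\ell]$ such that
\[
u(\sigma)z=bz\quad\text{for some $b\in G$ with}\quad d(b,e)\le1,\quad \dist(\Ad(b)\fm,\fm)\le2^{-\ell/\theta},
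\]
has measure at least $2^{(1-\theta)\ell}$. We write $\cS(\theta,\eta,T)$ for the set of points which are $(\theta,\ell)$-singular for some $\ell\in[\eta T,T]$.
\end{defn}

Informally, the orbit of a singular point spends a large part of its time extremely close to one bounded piece of an orbit of the proper subgroup $N_G(\fm)$. The parameter $\theta$ may be taken as small as we like.

We say that a lattice has \emph{gap $(c,A)$} if
\[
\Big|\int\varphi(u(r)x)\varphi(x)\dd\mu(x)\Big|\le A(1+|r|)^{-c}\|\varphi\|_S^2
\]
for all real $\varphi$ of mean zero. Every lattice has a gap \cite{BC,KM1}. If $G$ is simple with property (T), then $c$ and $A$ depend only on $G$ and $H$ \cite{Co,Oh}.

\begin{thm}\label{thm:equi}
For all $\theta,c\in(0,1)$ there are $\eta,T_0>0$, depending only on $G,H,\theta,c$, such that the following holds. Let $t\ge T\ge T_0$ be integers. Let $\Gamma$ be any lattice with covolume at most $2^{\eta T}$ and gap $(c,2^{\eta T})$. Given $x\in X$, let $\cR$ be the set of $r\in[0,1]$ such that
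\[
a(s)u(r)x\notin X_{2^{-\eta T}}\setminus\cS(\theta,\eta,T)\quad\text{for some integer }s\in[t-T,t].
\]
Then for every $f\in C_c^\infty(X)$,
\[
\Big|\int_0^1f(a(t)u(r)x)\dd r-\int f\dd\mu\Big|\ll\big(2^{-\eta T}+\Leb(\cR)\big)\|f\|_S .
\]
\end{thm}

This is a consequence of the next theorem, in which $\Gamma$ need not be a lattice, nor finitely generated, and no spectral gap is assumed.

\begin{thm}\label{thm:dim}
For all $\theta,\eps_0\in(0,1)$ there are $\eta,T_0>0$, depending only on $G,H,\theta,\eps_0$, such that the following holds for every discrete subgroup $\Gamma$ and every integer $T\ge T_0$. Let $K\subset X_{2^{-\eta T}}\setminus\cS(\theta,\eta,T)$ be covered by $2^{\eta T}$ unit balls. Let $x\in X$ and $I\subset[0,1]$ satisfy $\Leb(I)\ge2^{-\eta T}$ and
\[
a(s)u(r)x\in K\quad\text{for all $r\in I$ and all integers }0\le s\le T.
\]
Then there is an integer $m\in[\eta T,T]$ such that, for every integer $s\in[T-m,T]$, at least $2^{(\dim G-\eps_0)m}$ balls of radius $2^{-m}$ are needed to cover $\{a(s)u(r)x:r\in I\}$.
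\end{thm}

In higher rank the obstruction can be made algebraic without losing uniformity. Let $G$ be adjoint and absolutely simple, of real rank at least two, and let $\Gamma$ be any lattice. By Margulis' theorem \cite{Ma}, $\Gamma$ is arithmetic. Let $\K$ be its adjoint trace field. If $\K\ne\Q$, put $\cO=\Ad(\Gamma)\subset\End(\fg)$. If $\K=\Q$, fix a $\Gamma$-invariant lattice $\fg_\Z\subset\fg$ and put $\cO=\End(\fg_\Z)$. Let $\cW\subset\bigwedge\End(\fg)$ be the set of nonzero vectors
\[
T_1\wedge\dots\wedge T_p,\qquad T_i\in\cO,
\]
such that the $T_i$ span a unital subalgebra different from $\R$ and from $\End(\fg)$. The group $G$ acts on $\bigwedge\End(\fg)$ by conjugation, and $\Gamma$ preserves $\cW$.

\begin{thm}\label{thm:rank}
Let $G$ be as above. There are $A,\eta>0$, depending only on $G$ and $H$, such that for every lattice $\Gamma<G$, every $x=g\Gamma$, every $R\ge(2+\vol(X))^A$ and every integer $t\ge A\log R$, one of the following holds:
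\par (1) For all $f\in C_c^\infty(X)$,
\[
\Big|\int_0^1f(a(t)u(r)x)\dd r-\int f\dd\mu\Big|\ll R^{-\eta}\|f\|_S .
\]
\par (2) There is $w\in\cW$ with $\sup_{r\in[0,1]}\|a(t)u(r)gw\|\le R$.
\end{thm}

\begin{remark}
Theorem \ref{thm:rank} covers uniform and non-uniform lattices of all levels, over number fields of all degrees, with the same constants. No $w\in\cW$ is fixed by $G$, because $\fg$ is absolutely irreducible and is not a tensor product. Condition (2) forces $gw$ to be within $O(R2^{-t/2})$ of an $H$-fixed vector. If $gw$ is fixed by $H$, the whole orbit lies in a closed orbit of the proper subgroup which fixes $gw$.
\end{remark}

We give two consequences outside the arithmetic setting. The first is proved in \S\ref{sec:high}.

\begin{cor}\label{cor:infinite}
Let $G$ be simple with property (T), and let $\theta\in(0,1)$. There are $\eta,T_0>0$ such that for every discrete subgroup $\Gamma$ of infinite covolume, every $T\ge T_0$, every $K$ as in Theorem \ref{thm:dim} and every $x\in X$,
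\[
\Leb\{r\in[0,1]:a(s)u(r)x\in K\text{ for all integers }0\le s\le T\}\le2^{-\eta T}.
\]
\end{cor}

\begin{cor}\label{cor:product}
Let $\Gamma_1,\dots,\Gamma_k<\PSL(2,\R)$ be torsion free uniform lattices. Suppose that for some $D$,
\[
\big||\tr\gamma|-|\tr\gamma'|\big|\ge(|\tr\gamma|+|\tr\gamma'|)^{-D}
\]
for all nontrivial $\gamma\in\Gamma_i$ and $\gamma'\in\Gamma_j$ with $i\ne j$. Then all orbits of the product of the $k$ horocycle flows equidistribute at a polynomial rate, uniformly in the starting point.
\end{cor}

\begin{proof}[Proof assuming Theorem \ref{thm:equi}]
Let $H$ be the diagonal subgroup. It suffices to show that no point is $(\theta,\ell)$-singular when $\theta<1/(D+2)$ and $\ell$ is large. A Lie algebra containing $\fh$ has the form $\mathfrak{sl}_2\otimes W$ for a unital subalgebra $W\subset\R^k$. If it is proper, two coordinates $i\ne j$ agree on it. Hence the elements $b$ of Definition \ref{def:sing} satisfy $d(b_i,b_j)\ll2^{-\ell/\theta}$. Take $|\sigma|$ large. The $i$th and $j$th components of $b^{-1}u(\sigma)$ are conjugate to nontrivial elements of $\Gamma_i$ and $\Gamma_j$. The absolute values of their traces are $O(2^\ell)$ and differ by $O(2^{\ell-\ell/\theta})$. This contradicts the hypothesis.
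\end{proof}

By Liouville's inequality, the hypothesis holds when the groups have algebraic entries and no two of the surfaces share a geodesic length.

\begin{remark}
Two things are not proved here. The exponents come from an argument by contradiction, and we do not compute them. Also, for non-arithmetic $\Gamma$ we do not show that singular points are close to periodic orbits.
\end{remark}

\section{Preliminaries}

\subsection{Weights}
Let $\ve,\va,\vf$ be the standard basis of $\fh$, with $u(r)=\exp(r\ve)$. The eigenvalues of $\Ad a(t)$ are $2^{\lambda t}$, where $\lambda\in\frac12\Z$. Let $\Lambda\ge1$ be the largest weight and let $\fg^+$ be the sum of the positive weight spaces. Write $\fg=\bigoplus_{\lambda\ge0}\fg^{(\lambda)}$, where $\fg^{(\lambda)}$ is the $H$-isotypic component of highest weight $\lambda$. Then $\fg^{(0)}$ centralizes $H$, and
\begin{equation}\label{eq:bracket}
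[\fg^{(\lambda)},\fg^{(\lambda')}]\subset\bigoplus_{\nu\le\lambda+\lambda'}\fg^{(\nu)},\qquad[\fg^{(0)}+\fh,\fg^{(\lambda)}]\subset\fg^{(\lambda)} .
\end{equation}
We choose the norm on $\fg$ so that $\Ad(H)$ is stable under transposition and the weight spaces are orthogonal. The orthogonal complement of an $H$-submodule is then a submodule. For a submodule $\fm$ put
\[
\dim_*\fm=\sum_{\lambda>0}\lambda\dim(\fm\cap\fg^{(\lambda)}).
\]

In any representation of $H$, let $\hw$ be the projection onto the highest weight vectors of positive weight, and let $v^0$ be the $H$-fixed component of $v$. For any fixed interval $J\ni0$,
\begin{equation}\label{eq:top}
\sup_{\sigma\in J}\|\hw(u(\sigma)v)\|\asymp_J\|v-v^0\| .
\end{equation}
Indeed, in an irreducible representation the coefficients of this polynomial in $\sigma$ are nonzero multiples of the coordinates of $v$.

\subsection{Polynomial estimates}
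We use two standard facts.

\emph{Remez's inequality.} If $P\ne0$ is a polynomial of bounded degree on a ball, then $\{|P|\le\tau\sup|P|\}$ has relative measure $O(\tau^\alpha)$. Using rational charts, the same holds on a fixed compact subset of $\SL(2,\R)^Q$, with constants depending on $Q$ and the degree.

\emph{\L ojasiewicz's inequality} \cite[Corollary 2.6.7]{BCR}. Let $F_1,F_2$ be continuous semialgebraic functions on a compact semialgebraic set. If $F_2$ vanishes wherever $F_1$ does, then $|F_2|^C\ll|F_1|$, with constants depending on $F_1$ and $F_2$.

\subsection{Entropy}
We write $\Ent$ for Shannon entropy. A \emph{copy of $A$ over $B$} is a random variable which has the same joint law with $B$ as $A$, and is conditionally independent, given $B$, of the variables already defined. Besides the chain rule we use the following fact. If $B_1,\dots,B_k$ are conditionally independent given $(A,B)$, then their mutual information with $A$, given $B$, is at most the sum of the individual mutual informations.

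\subsection{Outline of the proof}
In \S\ref{sec:high} we deduce equidistribution from Theorem \ref{thm:dim}. This is a form of Venkatesh's argument \cite{Ve}, used in the same way in \cite{LMW,Ya}.

To prove Theorem \ref{thm:dim}, we choose $r\in I$ at random and study the entropy of $a(s)u(r)x$ at polynomial scales, in the spirit of Hochman \cite{Ho}. In \S\ref{sec:noloss} we prove a convexity inequality. It is a relative of the subcritical projection bounds of B\'enard and He \cite{BH} and of the submodularity inequality of \cite{Li}, and its proof follows Lov\'asz \cite{Lo}. It shows that entropy does not decrease with time. In \S\ref{sec:H} it also shows that the orbit has full dimension along $H$. This replaces the entropy step of \cite{MT}. Solan \cite{So} has studied invariant measures of almost full dimension along a unipotent subgroup.

The main step is in \S\ref{sec:drift}. We let two nearby points of the orbit drift apart, as in \cite{R1,BQ,EL}. Their final displacement $d$ is decided by early digits of $r$. The final position has bounded entropy, so it forgets those digits. Hence $d$ is independent of the position, and the orbit has full dimension along $d^{-1}Hd$ as well.

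In \S\ref{sec:group} we let $\fm$ be the Lie algebra generated by $\fh$ and by independent samples of $\log d$. The orbit has full dimension along $\fm$. Its dimension is also at most that of $\fm$, in a scaling which ignores the centralizer of $H$. In \S\ref{sec:proof} we deduce that either $\fm=\fg$ or the orbit contains singular points. No initial dimension is needed, which is why arithmetic does not enter.

Theorem \ref{thm:rank} is proved in \S\ref{sec:rank}. The closing and avoidance arguments there are modelled on \cite{DM,LMMS,LMMSW}, and are arranged so that the constants do not depend on $\Gamma$.

\section{From high dimension to effective equidistribution}\label{sec:high}

\begin{lemma}\label{lm:cover}
Let $R\ge2$ and $0<c<1$. Let $\varphi:X\to[-1,1]$ be $1$-Lipschitz and square integrable, with
\[
\Big|\int\varphi(u(r)x)\varphi(x)\dd\vol(x)\Big|\le R(1+|r|)^{-c}.
\]
Let $m\ge C\log R$, $\ell=\lfloor m/2\Lambda\rfloor$ and $\psi(y)=\int_0^1\varphi(a(\ell)u(r)y)\dd r$. Then
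\[
X_{1/R}\cap\{u(\sigma)y:0\le\sigma\le1,\ \psi(y)\ge1/R\}
\]
is covered by $O_c(R^42^{m\dim G-c\ell})$ balls of radius $2^{-m}$.
\end{lemma}

\begin{proof}
Expanding the square gives $\int\psi^2\dd\vol\ll_cR2^{-c\ell}$. The function $\psi$ is $O(2^{m/2})$-Lipschitz, and $\psi(u(\sigma)y)-\psi(y)=O(|\sigma|)$. So the $2^{-m}$-neighborhood of our set lies in $O(R)$ translates of $\{\psi\ge1/2R\}$. Its volume is therefore $O_c(R^42^{-c\ell})$. Now take a maximal separated subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi} assuming Theorem \ref{thm:dim}]
By cutting $[0,1]$ into intervals of length $2^{T-t}$ we may assume that $t=T$. Normalize the real function $f$ so that $\varphi=f-\int f\dd\mu$ is $1$-Lipschitz and $\|\varphi\|_S\le1$. Let $\eta_0$ be given by Theorem \ref{thm:dim} for $\eps_0=c/4\Lambda$, and let $\eta$ be much smaller than $c\eta_0$. Changing the sign of $f$ if necessary, suppose that
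\[
\beta:=\int_0^1\varphi(a(T)u(r)x)\dd r>2\big(2^{-\eta T}+\Leb(\cR)\big).
\]
Let $\varphi_s(r)$ be the average of the integrand over the dyadic interval of length $2^{-s}$ which contains $r$. This is a martingale bounded by $1$. Stopping it when it first falls below $\beta/2$ shows that
\[
I_0=\{r:\varphi_s(r)\ge\beta/2\text{ for all }s\le T\}
\]
has measure at least $\beta/2$.

Theorem \ref{thm:dim} applies to $I=I_0\setminus\cR$ and gives $m\ge\eta_0T$. Let $\ell$ and $\psi$ be as in Lemma \ref{lm:cover}, with $R=2^{2\eta T}$. For $r\in I$ we have $a(T-\ell)u(r)x=u(\sigma)y$, where $0\le\sigma\le1$ and $\psi(y)=\varphi_{T-\ell}(r)\ge1/R$. The lemma covers these points by fewer than $2^{(\dim G-\eps_0)m}$ balls, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinite} assuming Theorem \ref{thm:dim}]
Let $\varphi\ge0$ be supported in the unit neighborhood of $K$, with $\|\varphi\|_S$ small and $\varphi\gg1$ on $K$. The space $L^2(X)$ has no invariant vector. By property (T) \cite{Co,Oh}, Lemma \ref{lm:cover} applies to $\varphi$ with $R=2^{2\eta T}$ and with $c$ depending only on $G$ and $H$.

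Suppose that the set in the statement has measure $\beta>2^{-\eta T}$. Remove from it all dyadic intervals in which it has density less than $\beta/2$. The remaining set $I$ has measure at least $\beta/2$, and $\varphi_s\gg\beta$ on $I$ for all $s\le T$. We conclude as in the previous proof.
\end{proof}

\section{Basic reduction}\label{sec:reduction}

From here to the end of \S\ref{sec:proof} we assume that Theorem \ref{thm:dim} fails for some $\theta$ and $\eps_0$. For every $i\ge1$ we then have a counterexample $(\Gamma,T,K,x,I)$ with $\eta=1/i$ and $T\ge i$. Put
\[
n=\lceil T/i^{1/2}\rceil,\qquad\rho=2^{-\lceil T/i^{3/4}\rceil}.
\]
Then $\eta T=o(n)$, $n=o(T)$ and $\rho=2^{-o(n)}$. Moreover $\rho$ is much smaller than the injectivity radius on $K$. We measure times and scales in units of $n$. We omit integer parts, since they change entropies by $O(1)$.

Let $r$ be uniformly distributed on $I$. For real $t\le0$ and $\ell$ write
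\[
z_t=a(T+tn)u(r)x\in K,\qquad a^\ell=a(\ell n).
\]
For real $t$, let $\cP_t$ be the dyadic interval of length $\rho2^{-T-tn}$ which contains $r$. Knowing $\cP_t$ confines $z_t$ to a segment of a $u$-orbit of length $\rho$. The density of $r$ is at most $2^{o(n)}$, so
\begin{equation}\label{eq:fresh}
\Ent(\cP_{t'}\mid\cP_t)=(t'-t)n-o(n)\qquad(t\le t').
\end{equation}

\subsection{Boxes}
For a subspace $\fs\subset\fg$ and $b\ge0$, let $\fs(b)$ be the ball of radius $\rho2^{-bn}$ in $\fs$. For a nonzero vector $v$ we write $v(b)$ for $(\R v)(b)$. A \emph{box} is a symmetric convex set $D$ such that
\[
\fg(b)\subset D\subset C\fg(0)\ \text{ for some fixed }b,\qquad[D,D]\subset C\rho D .
\]
For example, $\fs(c)+\fg(b)$ is a box when $\fs$ is a subalgebra. By the Baker--Campbell--Hausdorff formula, $\exp(D)\exp(D)\subset\exp(3D)$.

Choose a maximal family of disjoint sets $\exp(D)y$ with $y\in K$. Use it to partition $K$ into cells, one for each $y$, contained in $\exp(CD)y$. Let $[z]_D$ be the cell of $z$. There are $2^{O(n)}$ cells, and a set $\exp(CD)y'$ meets $O(1)$ of them. We say that $A$ \emph{determines} $B$ if $B$ takes $O(1)$ values once $A$ is known. The following are immediate.
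\begin{enumerate}
\item[(B1)] If $D\subset D'$, then $[z]_D$ determines $[z]_{D'}$. Given $[z]_{D'}$, the cell $[z]_D$ takes $O(\vol D'/\vol D)$ values.
\item[(B2)] $[z]_{D\cap D'}$ and the pair $([z]_D,[z]_{D'})$ determine each other.
\item[(B3)] If $z'\in\exp(CD)gz$ for a known $g$, and $D'=\Ad(g^{-1})D$ is a box, then $[z']_D$ and $[z]_{D'}$ determine each other.
\end{enumerate}

\subsection{Limits}
Let $N$ and $L$ be large. From now on $t$ is uniformly distributed on $[-2N,-N]\cap n^{-1}\Z$, independently of $r$, and
\[
\omega=(t,\cP_{t-L}).
\]
We let $i\to\infty$, then $N\to\infty$, then $L\to\infty$, each along a non-principal ultrafilter. We write $\cE$ and $\cI$ for the limits of entropy and mutual information divided by $n$. We write $\bP$ and $\bE$ for the limits of probabilities and expectations. An event holds \emph{with high probability} if its limiting probability is $1$. We shall often use the following consequence of the chain rule.
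\begin{enumerate}
\item[(E)] Suppose that, given $B$, the variable $A$ takes at most $2^{\beta n+o(n)}$ values. Suppose that on an event $F$ it takes at most $2^{(\beta-\delta)n+o(n)}$ values. Then $\delta\,\bP(F)\le\beta-\cE(A\mid B)$.
\end{enumerate}

For a box $D$ put
\[
h(D)=\cE([z_t]_D\mid\omega).
\]
Before the last limit is taken, this quantity is a bounded nondecreasing function of $L$. It does not change if $t$ is shifted by a constant. Therefore, for fixed $\ell$,
\begin{equation}\label{eq:stat}
\cE([z_{t-\ell}]_D\mid\omega)=h(D),\qquad h(\Ad(a^{-\ell})D)=h(D),
\end{equation}
where the second identity holds when both sets are boxes. For the same reason,
\begin{equation}\label{eq:forget}
\lim_{L_0\to\infty}\cI\big([z_t]_D;\cP_{t-L_0}\mid\omega\big)=0 .
\end{equation}

Finally, suppose that $D'$ is a box of width comparable to $\rho2^{-(c+\ell)n}$ in the direction $\ve$, and that $D=D'+\ve(c)$ is a box. Then $\cP_{t+c}$ determines $[z_t]_D$, and together with $[z_t]_{D'}$ it determines $\cP_{t+c+\ell}$. So \eqref{eq:fresh} and (B1) give
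\begin{equation}\label{eq:Ufull}
h(D')=h(D)+\ell .
\end{equation}

\section{No loss of dimension along the flow}\label{sec:noloss}

The first two results of this section also hold, with the same proofs, when $t\le0$ is fixed and the conditioning on $\omega$ is omitted.

Let $r_1,r_2$ be copies of $r$ over $(\omega,\cP_t)$. Then $z_t(r_j)=u(\sigma_j)z_t(r)$ with $|\sigma_j|\le\rho$. We round $\sigma_j$ to a precision $2^{-\beta n}$, where $\beta$ is large in terms of the boxes under consideration.

\begin{lemma}\label{lm:rotate}
For $j=1,2$ and every box $D$,
\[
\cE([z_t]_D\mid\omega,\sigma_1,\sigma_2)=\cE([z_t]_{\Ad(u(-\sigma_j))D}\mid\omega,\sigma_1,\sigma_2)=h(D).
\]
Moreover $|\sigma_1|$ and $|\sigma_1-\sigma_2|$ are at least $2^{-o(n)}$ with high probability.
\end{lemma}

\begin{proof}
The pair $(\sigma_1,\sigma_2)$ takes $2^{2\beta n+o(n)}$ values. By \eqref{eq:fresh} it has entropy $2\beta n-o(n)$ given $(\omega,r)$, and also given $(\omega,r_j)$. So its limiting mutual information with each of these is zero. The identities follow from (B3), since $(\omega,r_j)$ has the law of $(\omega,r)$. The last claim follows from (E).
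\end{proof}

\begin{prop}\label{prop:convex}
Let $(\fq,\fr)$ be $(0,\fg)$ or $(\fh,\fh^\perp)$. Let $\ell>0$, $c\ge3\Lambda\ell$ and $b_1>b_0\ge2c$. Then
\[
\int_{b_0}^{b_1}\Big(h\big(\fq(c)+\Ad(a^{-\ell})\fr(b)\big)-h\big(\fq(c)+\fr(b)\big)\Big)\dd b\ge-C\ell^2 .
\]
\end{prop}

\begin{proof}
The set $\Ad(a^{-\ell})\fr(b)$ changes by a bounded factor under bounded lower triangular elements of $H$. The Weyl element takes it to $\Ad(a^\ell)\fr(b)$, up to a bounded factor. The group $H$ is transitive on pairs of distinct points of the projective line. Hence, with high probability, there is $g\in H$ of norm $2^{o(n)}$, depending on $\sigma_1,\sigma_2$, such that up to factors $2^{o(n)}$,
\begin{align*}
\Ad(u(-\sigma_1)a^{-\ell})\fr(b)&=\Ad(ga^{-\ell})\fr(b),\\
\Ad(u(-\sigma_2)a^{-\ell})\fr(b)&=\Ad(ga^{\ell})\fr(b).
\end{align*}

Let $y$ be the center of $[z_t]_{\fg(c)}$. Write $z_t=\exp(q)\exp(w)y$ with $q\in C\fq(c)$ and $w\in C\fr(c)$. The displacement between two such points is $\exp(q'')\exp(w'')$, where $q''\in C\fq(c)$ and $w''=(1+O(2^{-cn}))(w'-w)$. Since $c\ge3\Lambda\ell$, the cells of all the boxes above can be read linearly in $w$, once $y$ is known.

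Take a basis of $\fr$ consisting of weight vectors, with weights $\lambda=(\lambda_j)$. Let $w_j$ be the coordinates of $w$ in the image of this basis under $\Ad(g)$. For a vector $\beta=(\beta_j)$, let $F(\beta)$ be the limiting entropy of $y$ together with the dyadic intervals of length $2^{-\beta_jn}$ containing the $w_j$, given $(\omega,\sigma_1,\sigma_2)$. By Lemma \ref{lm:rotate},
\[
h\big(\fq(c)+\Ad(a^{-\ell})\fr(b)\big)=F(b\one+\ell\lambda)=F(b\one-\ell\lambda),
\]
and $h(\fq(c)+\fr(b))=F(b\one)$. Put $\bar F(\xi)=\int_{b_0}^{b_1}F(b\one+\xi)\dd b$. We must show that
\begin{equation}\label{eq:mid}
\bar F(\ell\lambda)+\bar F(-\ell\lambda)\ge2\bar F(0)-C\ell^2 .
\end{equation}

The function $F$ is Lipschitz and submodular. So
\[
\bar F(\xi\vee\xi')+\bar F(\xi\wedge\xi')\le\bar F(\xi)+\bar F(\xi'),
\]
and for $\xi,s=O(\ell)$,
\begin{equation}\label{eq:shift}
\bar F(\xi+s\one)=\bar F(\xi)+s\kappa+O(\ell^2),\qquad\kappa=F(b_1\one)-F(b_0\one).
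\end{equation}
Put $\tau=\ell/2$ and $S_m=\{j:\lambda_j+\Lambda\ge m/2\}$ for $1\le m\le4\Lambda$. Let $\xi_m=\tau(\one_{S_1}+\dots+\one_{S_m})$, so that $\xi_{4\Lambda}=\ell\lambda+\ell\Lambda\one$. For $\xi=\xi_{m+1}-m\tau\one$ we have
\[
\xi\vee0=\tau\one_{S_{m+1}},\qquad\xi\wedge0=\xi_m-m\tau\one .
\]
Submodularity and \eqref{eq:shift} give
\[
\bar F(\xi_{m+1})-\bar F(\xi_m)\ge\bar F(\tau\one_{S_{m+1}})-\bar F(0)-O(\ell^2).
\]
Summing over $m$,
\[
\bar F(\ell\lambda+\ell\Lambda\one)-\bar F(0)\ge\sum_m\big(\bar F(\tau\one_{S_m})-\bar F(0)\big)-O(\ell^2).
\]
The same holds with $-\lambda$ in place of $\lambda$ and the complements $S_m^c$ in place of $S_m$. Also
\[
\bar F(\tau\one_{S_m})+\bar F(\tau\one_{S_m^c})-2\bar F(0)\ge\bar F(\tau\one)-\bar F(0)=\tau\kappa+O(\ell^2).
\]
Adding the two inequalities and using \eqref{eq:shift} again, we obtain \eqref{eq:mid}.
\end{proof}

\begin{cor}\label{cor:mono}
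For $b>0$, the function $e(t,b)=\lim_i\Ent([z_t]_{\fg(b)})/n$ is nondecreasing in the fixed time $t\le0$.
\end{cor}

\begin{proof}
By (B3) and Proposition \ref{prop:convex} with $\fq=0$, for small $\ell$ the integral $\int_{b_0}^{b_1}e(t,b)\dd b$ drops by at most $C\ell^2$ when $t$ increases by $\ell$. Sum over $O(1/\ell)$ steps and let $\ell\to0$. Since $e$ is Lipschitz in $b$, we may then let $b_1\to b_0$.
\end{proof}

\section{Full dimension along $H$}\label{sec:H}

\begin{prop}\label{prop:Hfull}
For all $b>0$ we have $h(\fg(b))-h(\fh(0)+\fg(b))=3b$.
\end{prop}

\begin{proof}
Fix $0<c\le b$ and $0<\ell\le c/4\Lambda$, and put $D=\fh(c)+\fg(b)$. We show that
\begin{equation}\label{eq:window}
h(D)-h(\fh(c-\ell)+\fg(b))=3\ell .
\end{equation}
The proposition follows by adding such windows, since $h(\fh(c)+\fg(b))$ is Lipschitz in $c$.

Let $\fr=\fh^\perp$. For large $\beta$ put $E_\beta=\Ad(a^{-\ell})\fr(\beta)$ and
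\[
D'=\ve(c+\ell)+\va(c)+\vf(c-\ell)+E_\beta .
\]
By \eqref{eq:stat}, $h(D')=h(\fh(c)+\fr(\beta))$. Let $\delta>0$. By Proposition \ref{prop:convex} applied to a long interval, there are arbitrarily large $\beta$ with
\[
h(D')\le h(\fh(c)+E_\beta)+\delta .
\]
Up to bounded factors, $D\cap D'=\ve(c+\ell)+\va(c)+\vf(c)+E_\beta$. So \eqref{eq:Ufull} gives $h(D\cap D')=h(\fh(c)+E_\beta)+\ell$. Since $D'\subset C(D+\vf(c-\ell))$, (B1) and (B2) give
\[
h(D)-h(D+\vf(c-\ell))\ge\cE([z_t]_D\mid[z_t]_{D'},\omega)=h(D\cap D')-h(D')\ge\ell-\delta .
\]
As $\delta$ is arbitrary, we have shown that
\begin{equation}\label{eq:line}
\cE([z_t]_D\mid[z_t]_{D+v(c-\ell)},\omega,\sigma_1,\sigma_2)=\ell
\end{equation}
for $v=\vf$. Here we used Lemma \ref{lm:rotate} to add the conditioning on $\sigma_1,\sigma_2$. By the same lemma, \eqref{eq:line} holds for $v=\Ad(u(-\sigma_1))\vf$. By \eqref{eq:Ufull} it holds for $v=\ve$.

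With high probability these three vectors form a basis of $\fh$ with determinant at least $2^{-o(n)}$. Inside a cell of $\fh(c-\ell)+\fg(b)$, the cell $[z_t]_D$ is described by the three coordinates in this basis, because $2(c-\ell)\ge c$. By \eqref{eq:line} each coordinate has entropy $\ell$ given the other two. So together they have entropy at least $3\ell$. The reverse inequality is (B1). This proves \eqref{eq:window}.
\end{proof}

\section{Dimension improvement --- the drift}\label{sec:drift}

\subsection{List of constants}
Fix $0<\eps<1/2$. It will be chosen small in terms of $\theta$ and $\eps_0$. For $\ell\ge0$ put
\[
B_\ell=\fg^{(0)}(\eps\ell)+\sum_{\lambda>0}\fg^{(\lambda)}(\lambda\ell).
\]
By \eqref{eq:bracket} this is a box. Bounded elements of $H$ and of its centralizer change it by a bounded factor. Let
\[
\Delta=\limsup_{\ell\to\infty}h(B_\ell)/\ell .
\]
The remaining constants are chosen in the following order.
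\begin{enumerate}
\item $k=\lceil\dim G/\eps\rceil$. We write $C_k$ for constants which may also depend on $k$.
\item $b_0>0$ is so large that $h(B_b)\le(\Delta+\eps)b$ for all $b\ge b_0$.
\item $b_0<b_1<\dots<b_{2k}=c$, with all ratios $b_{j+1}/b_j$ large in terms of $k$ and $\eps$.
\item $L_0<L_1$ are large. After the limits of \S\ref{sec:reduction}, we let $L_1\to\infty$ along a sequence on which $h(B_{L_1})/L_1\to\Delta$. Then we let $L_0\to\infty$.
\end{enumerate}
From now on $\cE,\cI,\bP,\bE$ include these two further limits, again along ultrafilters.

\subsection{Pairs of nearby points}
Let $\ell$ be uniformly distributed on $[L_0,L_1]\cap n^{-1}\Z$, independently of $(t,r)$. Put
\[
Y=[z_{t-\ell}]_{B_\ell},
\]
and let $r'$ be a copy of $r$ over $(\omega,\ell,Y)$. Primes denote objects attached to $r'$. The variables $r$ and $r'$ are exchangeable given $(\omega,\ell)$.

\begin{lemma}\label{lm:past}
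For $s\in\{0,c\}$ we have $\cI(r;\cP'_{t-\ell+s}\mid\omega,\ell,\cP_{t-\ell+s})=0$.
\end{lemma}

\begin{proof}
Everything below is conditioned on $(\omega,\ell)$, and we take the limit $i\to\infty$ first. Write $P=\cP_{t-\ell+s}$ and $P'=\cP'_{t-\ell+s}$. Let $\bar Y$ be the cell of $z_{t-\ell}$ for the box $B_\ell+\ve(s)$. The information in question equals $\cI(r;P')-\cI(P;P')$.

Each of $P$ and $P'$ determines $\bar Y$, so $\cI(P;P')\ge\cE(\bar Y)$. By (B1), $\cE(Y)\le\cE(\bar Y)+\bE(\ell-s)$. The pair $(P',Y)$ determines $\cP'_t$, so $\cE(Y\mid P')\ge\bE(\ell-s)$ by \eqref{eq:fresh}. Hence
\[
\cI(r;P')\le\cI(Y;P')\le\cE(\bar Y).\qedhere
\]
\end{proof}

Write $z'_{t-\ell}=\exp(w)z_{t-\ell}$ with $w\in CB_\ell$, and put
\[
\hat w=\sum_{\lambda>0}2^{\lambda\ell n}w^{(\lambda)}\in C\fg(0).
\]
Applying $a^\ell$, we get
\begin{equation}\label{eq:drift}
z'_t=\exp\big(\hw(\hat w)+O(2^{-\eps\ell n})\big)z_t .
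\end{equation}

Consider two outcomes with the same values of $(\omega,\ell,\cP_{t-\ell},\cP'_{t-\ell})$, and denote their displacements by $w_0$ and $w$. Their points $z_{t-\ell}$ differ by some $u(\sigma)$ and their points $z'_{t-\ell}$ by some $u(\sigma')$, where $|\sigma|,|\sigma'|\le\rho$. By the bound on the injectivity radius,
\[
\exp(w)=u(\sigma'-\sigma)\exp(\Ad(u(\sigma))w_0).
\]
This forces $|\sigma'-\sigma|\ll2^{-\ell n}$. Since $[\ve,B_\ell]\subset CB_\ell$, the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq:poly}
\hat w\in\Ad(u(\sigma))\hat w_0+\R\ve+O(2^{-\ell n}).
\end{equation}

Now put
\[
p=(\ell,\cP_{t-\ell+c},\cP'_{t-\ell+c}).
\]
If the two outcomes also have the same $p$, then $|\sigma|\le2^{-cn}$. So we can choose $\xi\in\fg^+\cap C\fg(0)$, depending only on $(\omega,p)$, with
\begin{equation}\label{eq:xi}
\hw(\hat w)\in\xi+\R\ve+O(2^{-cn}),\qquad[\xi,\ve]=0 .
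\end{equation}
Put $\fh_\xi=\Ad(\exp(-\xi))\fh$ and $Z=[z_t]_{\fg(c)}$.

\begin{prop}\label{prop:drift}
We have $\cI(Z;p\mid\omega)=0$. For $0<b<c$,
\[
\cE\big([z_t]_{\fg(b)}\mid[z_t]_{\fh_\xi(0)+\fg(b)},\omega,p\big)=3b .
\]
\end{prop}

\begin{proof}
By the chain rule, and since $\ell\ge L_0$,
\[
\cI(Z;p\mid\omega)\le\cI(Z;\cP_{t-L_0+c}\mid\omega)+\cI(r;\cP'_{t-\ell+c}\mid\omega,\ell,\cP_{t-\ell+c}).
\]
The first term vanishes by \eqref{eq:forget}, and the second by Lemma \ref{lm:past}. By symmetry $\cI(Z';p\mid\omega)=0$ as well.

By \eqref{eq:drift} and \eqref{eq:xi},
\[
z'_t\in\exp\big(C(\fh(0)+\fg(b))\big)\exp(\xi)z_t .
\]
So (B3) gives
\[
\cE([z_t]_{\fh_\xi(0)+\fg(b)}\mid\omega,p)=\cE([z'_t]_{\fh(0)+\fg(b)}\mid\omega,p)=h(\fh(0)+\fg(b)).
\]
Also $\cE([z_t]_{\fg(b)}\mid\omega,p)=h(\fg(b))$. Subtract, and apply Proposition \ref{prop:Hfull}.
\end{proof}

\section{Dimension improvement --- the generated subgroup}\label{sec:group}

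\subsection{Choice of the subalgebra}
Take $k$ copies of the triple $(\ell,r,r')$, conditionally independent given $(\omega,Z)$. Let $p_1,\dots,p_k$ and $\xi_1,\dots,\xi_k$ be the corresponding data. Let $q_j(b)$ be the least dimension of a subalgebra which contains $\fh$ and is within $2^{-bn}$ of each of $\xi_1,\dots,\xi_j$. It is nondecreasing in $j$ and in $b$. So there is $j<k$ with
\[
\bE\big(q_{j+1}(b_{2j+2})-q_j(b_{2j})\big)\le\eps .
\]
Fix this $j$, and put
\[
b_-=b_{2j},\qquad b=b_{2j+1},\qquad b_+=b_{2j+2},\qquad\Omega=(\omega,p_1,\dots,p_j).
\]
From now on $(\ell,r,r')$ denotes the $(j+1)$st copy. By conditional independence and Proposition \ref{prop:drift},
\begin{equation}\label{eq:indep}
\cI(\ell,r,r';\Omega\mid\omega)\le\cI(Z;\Omega\mid\omega)=0 .
\end{equation}

Let $\fm=\fm(\Omega)$ be a subalgebra which realizes $q=q_j(b_+)$. Let $M$ be the corresponding connected group. Call $\Omega$ \emph{good} if $q_j(b_-)=q$. This has probability at least $1-\eps$.

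Let $\xi_1^\circ,\dots,\xi_j^\circ\in\fm\cap\fg^+$ be the orthogonal projections of $\xi_1,\dots,\xi_j$ to $\fm$. Put $d_0=e$ and $d_l=\exp(\xi_l^\circ)$ for $1\le l\le j$. Let $l_1,\dots,l_Q$ be the list $0,\dots,j$ repeated $\dim G$ times, and define
\[
\Phi:H^Q\to M,\qquad\Phi(h_1,\dots,h_Q)=(d_{l_Q}^{-1}h_Qd_{l_Q})\cdots(d_{l_1}^{-1}h_1d_{l_1}).
\]
For $\mathbf h,\mathbf h^1,\dots,\mathbf h^q\in H^Q$ put
\[
J(\mathbf h)=\Big\|\bigwedge\nolimits^q\dd\Phi(\mathbf h)\Big\|^2,\qquad
W(\mathbf h^1,\dots,\mathbf h^q)=\Big\|\bigwedge_{l=1}^q\Ad(\Phi(\mathbf h^l))^{-1}\ve\Big\|^2,
\]
where $\dd\Phi$ is trivialized by right translation. These are polynomials of degree at most $C_k$.

\begin{lemma}\label{lm:generate}
(1) If $\Omega$ is good, then the suprema of $J$ and $W$ over the unit balls are at least $2^{-C_kb_-n}$.
\par (2) With probability at least $1-\eps$, we have $\dist(\xi_{j+1},\fm)\le2^{-b_+n/2}$.
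\end{lemma}

\begin{proof}
Consider the iterated brackets, of length at most $\dim G$, of $\ve,\va,\vf,\xi_1,\dots,\xi_j$. Let $\Psi(\xi_1,\dots,\xi_j)$ be the largest norm of a wedge of $q$ of them. It vanishes exactly when these vectors generate an algebra of dimension less than $q$. If $\Omega$ is good, the tuple $(\xi_l)$ is at distance at least $2^{-b_-n}$ from the zero set of $\Psi$. By \L ojasiewicz's inequality, $\Psi(\xi_1,\dots,\xi_j)\ge2^{-C_kb_-n}$. The same then holds for $(\xi_l^\circ)$.

For (2), with probability at least $1-\eps$ we have $q_{j+1}(b_+)=q_j(b_-)=q$. Then $\fm$ and a subalgebra realizing $q_{j+1}(b_+)$ are both within $2^{-(b_+-C_kb_-)n}$ of the span of the $q$ brackets above. This gives (2).

For (1), consider the compact semialgebraic set of tuples in the unit ball of $\fg^+$ which generate with $\fh$ an algebra of dimension at most $q$. By \L ojasiewicz's inequality, it suffices to show that neither $J$ nor $W$ vanishes identically when this algebra, say $\fm$, has dimension $q$.

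Let $\fm'\subset\fm$ be generated by the algebras $\Ad(d_l^{-1})\fh$. It contains $\va$ and $\Ad(d_l^{-1})\va$. For any subalgebra $\fs\subset\fg^+$ normalized by $\va$, the map $d\mapsto\Ad(d^{-1})\va$ is a bijection from $\exp\fs$ onto $\va+\fs$. Applying this to $\fm'\cap\fg^+$ and to $\fg^+$ shows that $\log d_l\in\fm'$. So $\fm'=\fm$.

Each run through the list $0,\dots,j$ increases the dimension of the Zariski closure of the set of products, until that closure is a group. Hence $\Phi$ has rank $q$ somewhere, and $J\ne0$. The vectors $\Ad(\Phi(\mathbf h))^{-1}\ve$ therefore span the ideal of $\fm$ generated by $\ve$. This ideal contains $\va$, hence $\fm\cap\fg^+$, hence all generators of $\fm$. So $W\ne0$.
\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
$\Delta\le\bE\dim_*\fm+C\eps$.
\end{prop}

\begin{proof}
Condition on $(\Omega,\ell,\cP_{t-\ell},\cP'_{t-\ell})$, fix one outcome $\hat w_0$, and let $\sigma$ be as in \eqref{eq:poly}. By \eqref{eq:fresh}, Lemma \ref{lm:past} and \eqref{eq:indep}, the interval of length $\rho2^{-cn}$ containing $\sigma$ has conditional entropy $c$ in the limit.

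Let $\pi$ be the projection to $\fm^\perp$. It commutes with $H$ and kills $\ve$. By \eqref{eq:top}, Remez's inequality and (E), with high probability
\[
\|\pi\hat w_0\|\le2^{o(n)}\|\hw(\Ad(u(\sigma))\pi\hat w_0)\| .
\]
Combine this with \eqref{eq:poly}, \eqref{eq:xi} and Lemma \ref{lm:generate}(2). With probability at least $1-\eps$ we get
\begin{equation}\label{eq:inm}
\dist(\hat w,\fm)\le2^{-b_+n/3}.
\end{equation}

When \eqref{eq:inm} holds, write $w=w^{(0)}+w_1+w_2$, where $w_1\in\fm\cap CB_\ell$ has no component in $\fg^{(0)}$ and $w_2\in2^{-b_+n/4}B_\ell$. We have $[w^{(0)},w_1]\in2^{-\eps\ell n}B_\ell$ and $2^{-\Lambda bn}B_\ell\subset B_{\ell+b}$. Hence
\[
\exp(w)\in\exp(CB_{\ell+b})\exp(w^{(0)})\exp(w_1).
\]
By volume, the possible elements $\exp(w^{(0)})$ are covered by $2^{C\eps bn}$ right translates of $\exp(B_{\ell+b}\cap\fg^{(0)})$. The possible elements $\exp(w_1)$ are covered by $2^{(\dim_*\fm+C\eps)bn}$ right translates of $\exp(B_{\ell+b}\cap\fm)$. The former elements preserve $B_{\ell+b}$ up to a bounded factor. So, given $(\Omega,\ell,r)$, the cell $Y^+=[z'_{t-\ell}]_{B_{\ell+b}}$ takes at most $2^{(\dim_*\fm+C\eps)bn}$ values on the event \eqref{eq:inm}. It always takes at most $2^{Cbn}$ values. Therefore
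\[
\cE(Y^+\mid\Omega,\ell,r)\le(\bE\dim_*\fm+C\eps)b .
\]

On the other hand, \eqref{eq:indep} lets us replace $\Omega$ by $\omega$ on the left. Since $r'$ is independent of $r$ given $(\omega,\ell,Y)$, the left side then equals $\cE(Y^+\mid\omega,\ell,Y)$. By \eqref{eq:stat} this is the limit of
\[
\frac1{L_1-L_0}\int_{L_0}^{L_1}\big(h(B_{\ell+b})-h(B_\ell)\big)\dd\ell ,
\]
which is $\Delta b$ by the choice of $L_1$.
\end{proof}

\subsection{Lower bound}
Put $b'=2\Lambda b$ and $\xi_0=0$. Given $\Omega$, define a Markov chain $z^0=z_t,z^1,\dots,z^Q$ by letting $z^\nu$ be a copy of $z^{\nu-1}$ over $\Omega$ and its cell for the box $\fh_{\xi_{l_\nu}}(0)+\fg(b')$. All $z^\nu$ have the same law given $\Omega$. We can write
\[
z^\nu=\exp\big(O(\rho2^{-b'n})\big)\,d_{l_\nu}^{-1}h_\nu d_{l_\nu}\,z^{\nu-1},\qquad h_\nu\in\exp(C\fh(0)),
\]
where $h_\nu$ belongs to a fixed $\rho2^{-b'n}$-net. The net has $O(2^{3b'n})$ points.

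By Propositions \ref{prop:Hfull} and \ref{prop:drift}, and since $\cI(Z;\Omega\mid\omega)=0$, the variable $h_\nu$ has entropy $3b'$ given $(\Omega,z^0,\dots,z^{\nu-1})$. With $\mathbf h=(h_1,\dots,h_Q)$ we obtain
\begin{equation}\label{eq:word}
z^Q=\exp\big(O(2^{-b'n})\big)\Phi(\mathbf h)z^0,\qquad\cE(\mathbf h\mid\Omega,z^0)=3Qb' .
\end{equation}

\begin{prop}\label{prop:lower}
We have
\begin{align}
\cE([z^Q]_{B_b}\mid\Omega,z^0)&\ge(\bE\dim_*\fm-C\eps)b,\label{eq:low1}\\
\cE([z^Q]_{\fg(b)}\mid\Omega,z^0)&\ge(\bE\dim\fm-C\eps)b.\label{eq:low2}
\end{align}
\end{prop}

\begin{proof}
Let $D$ be either box, and let $\tau=2^{-C_kb_-n}$ with $C_k$ large. By Lemma \ref{lm:generate}(1), Remez's inequality, (E) and \eqref{eq:word}, the event that $\Omega$ is good and $J(\mathbf h)<\tau$ has limiting probability zero.

The fibers of $\Phi$ have bounded degree, so their bounded pieces have bounded volume. By the coarea formula, $\Phi$ pushes Haar measure on the part of the unit ball where $J\ge\tau/2$ to a measure on $M$ with density $O_k(\tau^{-1})$. Given $(\Omega,z^0)$, the cell $[z^Q]_D$ confines $\Phi(\mathbf h)$ to a right translate of $\exp(C_kD\cap\fm)$. So on the event $J(\mathbf h)\ge\tau$, this cell leaves at most
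\[
2^{3Qb'n+o(n)}\,\tau^{-1}\vol_\fm(D\cap\fm)
\]
values for $\mathbf h$. The last volume is $O(2^{-bn\dim_*\fm})$ for $D=B_b$ and $O(2^{-bn\dim\fm})$ for $D=\fg(b)$. Now use \eqref{eq:word} and the chain rule. The error terms are $C_kb_-\le\eps b$ and, from those $\Omega$ which are not good, $C\eps b$.
\end{proof}

\section{Proof of the dimension theorem}\label{sec:proof}

We have $\cE([z^Q]_{B_b}\mid\Omega)\le h(B_b)\le(\Delta+\eps)b$. With Proposition \ref{prop:upper} and \eqref{eq:low1}, this gives
\begin{equation}\label{eq:little}
\cI\big(z^0;[z^Q]_{B_b}\mid\Omega\big)\le C\eps b .
\end{equation}
We use this to show that $z_t$ lies near few local orbits of the normalizer of $\fm$.

Let $y$ be the center of $[z_t]_{\fg(0)}$. It takes $2^{o(n)}$ values. Write $z_t=g_0y$ with $g_0\in\exp(C\fg(0))$. Let $V$ be a nearest point to $\Ad(g_0^{-1})\fm$ in a fixed $2^{-bn/3}$-net of the Grassmannian.

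\begin{lemma}\label{lm:few}
$\cE(V\mid\Omega)\le C\eps b$.
\end{lemma}

\begin{proof}
Run $\dim G$ copies of the chain, conditionally independent given $(\Omega,z^0)$. Let $\mathbf h^l$ be their increments, and let $A$ be the list of the $B_b$-cells of their endpoints. By \eqref{eq:little}, $\cI(z^0;A\mid\Omega)\le C\eps b$.

Every element of $\exp(CB_b)$ moves $\ve$ by $O(2^{-bn/2})$, because $\fg^{(0)}$ commutes with $\ve$. So $(y,A)$ specifies each of the vectors
\[
\Ad(g_0^{-1})\Ad(\Phi(\mathbf h^l))^{-1}\ve\in\Ad(g_0^{-1})\fm
\]
up to $O(2^{-bn/2})$. We apply Lemma \ref{lm:generate}(1), Remez's inequality, (E) and \eqref{eq:word}. Outside an event of probability at most $\eps$, the first $q$ of these vectors have a wedge of norm at least $2^{-C_kb_-n}$. In that case $(\Omega,y,A)$ determines $V$. Hence $\cE(V\mid\Omega,y,A)\le C\eps b$. Since $V$ is a function of $(\Omega,z^0)$,
\[
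\cE(V\mid\Omega)\le\cE(V\mid\Omega,y,A)+\cE(y)+\cI(z^0;A\mid\Omega)\le C\eps b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Put $\ell_0=\theta b/4$ and $\mathcal F=(\Omega,\cP_{t-\ell_0},y,V)$. By \eqref{eq:fresh}, \eqref{eq:indep} and Lemma \ref{lm:few},
\begin{equation}\label{eq:many}
\cE(\cP_t\mid\mathcal F)\ge\ell_0-C\eps b .
\end{equation}
Fix a value of $\mathcal F$ with $\fm\ne\fg$, and fix one of the corresponding points $z=z_t$. Every other such point can be written both as $u(\sigma)z$ with $|\sigma|\le\rho2^{\ell_0n}$, and as $gz$ with
\[
d(g,e)\ll\rho,\qquad\dist(\Ad(g)\fm,\fm)\ll2^{-bn/3}.
\]
Since $\ve\in\fm$, the same holds after changing $\sigma$ by at most $\rho$. For large $i$ we have $\ell_0n\in[\eta T,T]$, so the point $z\in K$ is not $(\theta,\lceil\ell_0n\rceil)$-singular. Therefore $\cP_t$ takes at most $2^{(1-\theta)\ell_0n+o(n)}$ values. By (E) and \eqref{eq:many},
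\[
\bP(\fm\ne\fg)\le C\eps\theta^{-2}.
\]
Now \eqref{eq:low2} gives
\[
h(\fg(b))\ge(\dim G-C\eps\theta^{-2})b .
\]
Here $C$ depends only on $G$ and $H$. Choose $\eps$ so that $C\eps\theta^{-2}<\eps_0/4$.

Conditioning does not increase entropy. So, in the notation of Corollary \ref{cor:mono}, there is a fixed $t_0\le-b$ with $e(t_0,b)\ge(\dim G-\eps_0/2)b$. By that corollary the same holds for every $t\in[-b,0]$. The function $t\mapsto\Ent([z_t]_{\fg(b)})/n$ is Lipschitz up to an error $o(1)$, so the bound holds uniformly on $[-b,0]$. Each ball of radius $2^{-bn}$ meets at most $2^{o(n)}$ cells. Thus, for infinitely many $i$, the conclusion of the theorem holds with $m=\lfloor bn\rfloor$. This contradicts the choice of the counterexamples.
\end{proof}

\section{Lattices of higher rank}\label{sec:rank}

In this section we prove Theorem \ref{thm:rank}. Put $\mathsf v=\log(2+\vol(X))$.

\subsection{Arithmetic input}
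We use the following facts \cite{Ma,BP}. The field $\K$ is totally real, and $\Gamma$ lies in the $\K$-points of a $\K$-form of $G$. This form is compact at all other real places. The traces $\tr\Ad\gamma$ are algebraic integers. Moreover
\[
[\K:\Q]\ll\mathsf v
\]
by \cite{BP} and \cite[\S3]{Be}.

Let $\dagger$ denote the adjoint with respect to the Killing form. The form $\langle S,S'\rangle=\tr(S{S'}^\dagger)$ extends to a $G$-invariant form on $\bigwedge\End(\fg)$.

Suppose that $\K\ne\Q$. Let $v\ne0$ be a wedge of elements of $\cO$, or a difference of two such wedges. Then $\langle v,v\rangle$ is an algebraic integer. At the other places the form is positive definite and $\Gamma$ acts by isometries. So the other conjugates of $\langle v,v\rangle$ are nonzero and $O(1)$. Its norm is a nonzero integer, and hence
\begin{equation}\label{eq:liouville}
\|gv\|^2\gg|\langle v,v\rangle|\ge2^{-C\mathsf v}\qquad\text{for all }g\in G .
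\end{equation}

Let $K_m$ be the set of points $g\Gamma\in X_{2^{-m}}$ such that $g\cW$ is $2^{-m}$-separated.

\subsection{Quantitative non-divergence and avoidance}
Fix $x=g\Gamma$, a constant $C_1$, and integers $t\ge3T$. In this subsection we assume that
\begin{equation}\label{eq:dioph}
\sup_{r\in[0,1]}\|a(s)u(r)gw\|>3\cdot2^{C_1T}\qquad\text{for all }w\in\cW,\ s\in[t-2T,t].
\end{equation}

\begin{lemma}\label{lm:nondiv}
For $m\ge C\mathsf v$ and $s\in[t-2T,t]$,
\[
\Leb\{r\in[-1,2]:a(s)u(r)x\notin K_m\}\ll2^{-\alpha m}.
\]
\end{lemma}

\begin{proof}
If $\K\ne\Q$, then $K_m=X$. This follows from \eqref{eq:liouville}, applied to differences of elements of $\cW$ and to $\Ad\gamma-1$.

Let $\K=\Q$, and scale $\fg_\Z$ to have covolume $1$. Let $\Sigma\subset\fg_\Z$ be a proper nonzero primitive sublattice. The endomorphisms which preserve $\Sigma$ form a subalgebra, whose $\Z$-basis gives a vector $w\in\cW$. For every $g'\in G$, the norm $\|g'w\|$ is the $(\dim G)$th power of the covolume of $g'\Sigma$. So \eqref{eq:dioph} implies that the covolume of $a(s)u(r)g\Sigma$ is at least $1$ for some $r\in[0,1]$.

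By the Kleinbock--Margulis theorem \cite[Theorem 5.2]{KM2}, the set of $r$ for which $a(s)u(r)g\fg_\Z$ has a nonzero vector shorter than $\varpi$ has measure $O(\varpi^\alpha)$. For the other $r$, all nonzero vectors of $a(s)u(r)g\bigwedge\cO$ have norm $\gg\varpi^C$. This bounds both the separation and the injectivity radius.
\end{proof}

Call $g'\Gamma$ \emph{$(m,m')$-flat} if some $w\in\cW$ satisfies $\|g'w\|\le2^m$ and $\|a(-m')g'w\|\le2^m$.

\begin{lemma}\label{lm:avoid}
Let $C\mathsf v\le m\le C_1T$, $0\le m'\le T$ and $s\in[t-T,t]$. Then
\[
\Leb\{r\in[-1,2]:a(s)u(r)x\text{ is $(m,m')$-flat}\}\ll2^{Cm-\alpha m'}+2^{-\alpha m}.
\]
\end{lemma}

\begin{proof}
For $w\in\cW$ put $v(r)=a(s-m')u(r)gw$, and let $v^+(r)$ be its component of positive weight. Suppose that $w$ witnesses flatness at some $r_0$. Let $J$ be the component of $\{r\in[-1,2]:\|v(r)\|<3\cdot2^m\}$ which contains $r_0$. By \eqref{eq:dioph}, $J$ has an endpoint at which $\|v\|=3\cdot2^m$.

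The $H$-fixed part of $v$ is constant and has norm at most $2^m$. So the remaining part has norm at least $2^{m+1}$ at this endpoint. The norm of $v$ changes by a factor of at least $3$ on $J$, so $2^{s-m'}\Leb(J)\gg1$. By \eqref{eq:top}, $\sup_J\|v^+\|\gg2^m$. Wherever $w$ witnesses flatness we have $\|v^+\|\ll2^{m-m'/2}$. By Remez's inequality, such points form a proportion $O(2^{-\alpha m'})$ of $J$.

It remains to sum over the pairs $(w,J)$. Let $F$ be the set of $r$ with $a(s-m')u(r)x\notin K_m$. The intervals $J$ which lie at least half in $F$ have a union of measure at most $4\Leb(F)\ll2^{-\alpha m}$. By separation, each $r\notin F$ belongs to $O(2^{Cm})$ of the pairs. So the other intervals have total length $O(2^{Cm})$.
\end{proof}

\subsection{A closing lemma}
Put $\mathsf d=(\dim G)^2$.

\begin{lemma}\label{lm:closing}
There is $C_1$, depending only on $G$ and $H$, with the following property. Let $A_0$ be large, let $\theta$ be small in terms of $A_0$, and let $\ell\ge\mathsf v/\theta$. Put
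\[
m_j=A_0^{\,j-\mathsf d-1}\ell\qquad(0\le j\le\mathsf d).
\]
If $z$ is $(\theta,\ell)$-singular, then there is $j<\mathsf d$ such that $u(\sigma)z$ is $(C_1m_j,m_{j+1}/3\Lambda)$-flat for a set of $\sigma\in[-2^\ell,2^\ell]$ of measure at least $2^{(1-\theta)\ell-1}$.
\end{lemma}

\begin{proof}
Write $z=g'\Gamma$ and $\delta=2^{-\ell/\theta}$. Let $\fm$ be as in Definition \ref{def:sing}, and let $\Sigma$ be the set of times $\sigma$ there, with $u(\sigma)z=b_\sigma z$. Let $\mathcal A_j\subset\End(\fg)$ be the unital algebra generated by the elements $\Ad\gamma$ with
\[
\gamma\in g'\Gamma g'^{-1},\qquad\|\Ad\gamma\|\le2^{m_j},\qquad\dist(\Ad(\gamma)\fm,\fm)\le\delta^{1/2}.
\]
It has a basis of words of length at most $\mathsf d$ in these generators. Let $v_j$ be the wedge of such a basis, so that $\|v_j\|\le2^{Cm_j}$.

If $\sigma,\sigma'\in\Sigma$ and $|\sigma-\sigma'|\le2^{m_j/3\Lambda}$, then
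\[
\gamma_{\sigma,\sigma'}=b_{\sigma'}^{-1}u(\sigma'-\sigma)b_\sigma
\]
gives one of the generators of $\mathcal A_j$. Since $\theta\ell$ is much smaller than $m_0$, we can take $j=0$ with $|\sigma-\sigma'|$ large. Then $\gamma_{\sigma,\sigma'}\ne e$. As $G$ is adjoint, $\mathcal A_0\ne\R$.

Each word in our bases is within $\delta^{1/2}2^{C\ell}$ of the proper subspace of endomorphisms which preserve $\fm$. If $\mathcal A_j=\End(\fg)$, it follows that $\|v_j\|\le\delta^{1/2}2^{C\ell}$. This contradicts \eqref{eq:liouville} when $\K\ne\Q$. When $\K=\Q$ it contradicts the fact that $\End(\fg_\Z)$ is unimodular. So all $\mathcal A_j$ are proper, and there is $j<\mathsf d$ with $\mathcal A_j=\mathcal A_{j+1}$. Put $v=v_j\in g'\cW$.

The generators of $\mathcal A_{j+1}$ normalize $\mathcal A_j$, so they multiply $v$ by a scalar. This scalar is $\pm1$. Indeed, if $\K\ne\Q$ they preserve $\langle v,v\rangle\ne0$, and if $\K=\Q$ they preserve a lattice in $\mathcal A_j$. Put $m'=m_{j+1}/3\Lambda$. For $\sigma,\sigma'\in\Sigma$ with $|\sigma-\sigma'|\le2^{m'}$ we get
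\[
\|u(\sigma'-\sigma)b_\sigma v\|=\|b_{\sigma'}v\|\ll2^{Cm_j}.
\]

Cut $[-2^\ell,2^\ell]$ into equal intervals of length between $2^{m'-1}$ and $2^{m'}$. Discard those in which $\Sigma$ has density less than $2^{-\theta\ell-2}$. This removes at most half of $\Sigma$. For each remaining $\sigma\in\Sigma$, Remez's inequality gives
\[
\sup_{|\tau|\le2^{m'}}\|u(\tau)b_\sigma v\|\le2^{Cm_j+C\theta\ell}\le2^{Cm_j}.
\]
By \eqref{eq:top}, every vector $v'$ satisfies
\[
\|a(-m')v'\|\ll\sup_{|r|\le1}\|a(m')u(r)a(-m')v'\|=\sup_{|\tau|\le2^{m'}}\|u(\tau)v'\| .
\]
Applying this to $v'=b_\sigma v$ shows that $u(\sigma)z=b_\sigma g'\Gamma$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $C_1$ be as in Lemma \ref{lm:closing}. Suppose that (2) fails, and put $T=\lfloor(\log R)/C_2\rfloor$ with $C_2$ large. Then \eqref{eq:dioph} holds. Choose $A_0$ large and then $\theta$ small. Let $\eta_1$ be the constant $\eta$ of Theorem \ref{thm:equi} for this $\theta$ and for the uniform gap given by property (T). If $A$ is large enough, then $t\ge3T$, $T\ge T_0$, and $\mathsf v$ is as small a multiple of $T$ as we wish. So Theorem \ref{thm:equi} applies, and it remains to bound $\Leb(\cR)$.

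Fix integers $s\in[t-T,t]$ and $\ell\in[\eta_1T,T]$. By Lemma \ref{lm:nondiv}, the point $a(s)u(r)x$ lies outside $X_{2^{-\eta_1T}}$ for a set of $r$ of measure $O(2^{-\alpha\eta_1T})$.

Suppose that $a(s)u(r)x$ is $(\theta,\ell)$-singular. By Lemma \ref{lm:closing}, flat points have density $\gg2^{-\theta\ell}$ in the interval of radius $2^{\ell-s}$ around $r$. By Fubini's theorem and Lemma \ref{lm:avoid}, the set of such $r$ has measure
\[
\ll2^{\theta\ell}\sum_{j<\mathsf d}\big(2^{Cm_j-\alpha m_{j+1}}+2^{-\alpha m_j}\big)\ll2^{-\theta\ell},
\]
by the choice of $A_0$ and $\theta$. Summing over $s$ and $\ell$, we get $\Leb(\cR)\ll2^{-\eta_2T}$ for some $\eta_2>0$ depending only on $G$ and $H$. Theorem \ref{thm:equi} now gives (1).
\end{proof}

\end{document}
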